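\documentclass[11pt]{amsart}
\usepackage{fullpage,cite,hyperref}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\bil}{bil}
\DeclareMathOperator{\iso}{iso}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ph}{\varphi}
\newcommand{\epsi}{\varepsilon}

\begin{document}
\title{The generalized Poincar\'e conjecture with polynomial distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Summary}

In dimensions at least five, a Lipschitz homotopy equivalence with the sphere can
be traded for a bilipschitz homeomorphism at polynomial cost:
\begin{thmA}\label{thm:lip}
  Let $M$ be a manifold of bounded geometry and dimension $n\geq5$, and let
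  $L\geq2$. Suppose there are $L$-Lipschitz maps $f:M\to S^n$ and $g:S^n\to M$ and
  an $L$-Lipschitz homotopy $M\times[0,1]\to M$ from the identity to $g\circ f$.
  Then there is an $L^{C(n)}$-bilipschitz homeomorphism $M\to S^n$.
\end{thmA}
Here $S^n$ is the unit round sphere, and a \emph{manifold of bounded geometry} is
a closed connected Riemannian manifold with sectional curvatures in $[-1,1]$ and
injectivity radius at least $1$.

In fact we determine, up to a power, how far any such manifold is from being
round. Let $\bil(M)$ be the infimum of the bilipschitz constants of homeomorphisms
$M\to S^n$. Let $\iso(M)$ be the infimum of those $T\geq2$ for which:
\begin{itemize}
\item $\vol M\leq T$;
\item every Lipschitz loop of length $\ell$ bounds a Lipschitz disk of area at most
  $T\ell$;
\item for $2\leq k\leq n/2$, every integral Lipschitz $k$-cycle of mass $\mu$ bounds
  an integral Lipschitz chain of mass at most $T\mu$.
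\end{itemize}
\begin{thmA}\label{thm:iso}
  Every manifold $M$ of bounded geometry and dimension $n\geq5$ satisfies
  $$c(n)\iso(M)^{\frac1{n+1}}\leq\bil(M)\leq\iso(M)^{C(n)}.$$
\end{thmA}
If we only know how to fill loops, the cost is exponential in the volume.
\begin{thmA}\label{thm:exp}
  Let $M$ be a homotopy $n$-sphere, $n\geq5$, of bounded geometry and volume $V$,
  in which every loop of length $\ell$ bounds a disk of area at most $D\ell$, with
  $D\geq2$. Then
  $$\bil(M)\leq D^{C(n)}e^{C(n)V}.$$
  On the other hand, there are such metrics on $S^n$ with $D$ bounded,
  $V\to\infty$, and $\bil\geq e^{c(n)V}$.
\end{thmA}

We follow the route taken by Stallings \cite{St1,St2} and Zeeman \cite{Zee} to the
qualitative theorem:
\begin{enumerate}
\item A skeleton of $M$ is coned off, and the cone is put in general position.
\item A ball containing the singularities of the cone, which exists by induction
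  on dimension, is pushed outward until it engulfs the skeleton.
\item The dual skeleton is treated likewise. The two balls are stretched to cover
  $M$, and an infinite repetition turns this cover into a homeomorphism with $S^n$.
\end{enumerate}
The difficulty lies in (2). Classically the ball advances one simplex at a time.
Bilipschitz constants multiply, so even a polynomial number of uniformly
bilipschitz moves only gives an exponential bound. We instead push along entire
columns of simplices at once, and along many columns in parallel, so that the
number of rounds depends only on $n$. For this the columns need disjoint tubular
neighborhoods of inverse polynomial width. This is thickness in the sense of
Gromov and Guth \cite{GrGu}, together with the control of angles added by Manin
and Weinberger \cite{MW}. Their estimates concern embeddings. We need both
properties for the strata of a singular map, and obtain them by bounding
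denominators.

\subsection*{Earlier bounds}
The problem of estimating the objects whose existence is asserted by
high-dimensional topology was raised by Gromov \cite{Gro}; for parametrizations of
manifolds in particular, see Semmes \cite[\S1]{Sem}. For Thom's cobordism theorem
there are polynomial and even nearly linear bounds \cite{CDMW,MW}. For the
theorems of Smale \cite{Sma}, Stallings and Zeeman, the known results are
negative. Nabutovsky \cite{Nab} showed that the complexity of standardizing a
sphere of dimension at least five has no computable bound in terms of its size,
because such a bound would certify simple connectivity. We know of no previous
explicit upper bound in the setting of any of the three theorems above. By
Theorem \ref{thm:exp}, the filling of loops is the only source of
superexponential distortion.

Some assumption on the local geometry is needed. Siebenmann and Sullivan \cite{SS}
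observed that the double suspension of the Poincar\'e homology sphere, a finite
polyhedron homeomorphic to $S^5$, is not bilipschitz to $S^5$.

\subsection*{What about diffeomorphisms?}
Our theorems apply to exotic spheres, so the homeomorphism cannot always be made a
diffeomorphism. We do not know whether it can be, with polynomial bounds, when $M$
is the standard smooth sphere. The method says nothing about $n=3$ or $4$, and we
have not tried to optimize $C(n)$.

\section{Polyhedra with small denominators}

We first replace $M$ by a simplicial complex. Complexes always carry the standard
simplexwise metric.
\begin{thm}\label{thm:tri}
  There is a $C=C(n)$ such that every $n$-manifold $M$ of bounded geometry and
  volume $V$ has the following properties after a $C$-bilipschitz change of metric.
  Its injectivity radius is at least $1/C$, and its curvature and the first three
  covariant derivatives of the curvature are bounded by $C$. There is a complex $K$
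  with at most $CV$ simplices, at most $C$ of them at any vertex, and a
  $C$-bilipschitz homeomorphism $K\to M$ which is smooth on each simplex, with
  second derivatives bounded by $C$.
\end{thm}
The change of metric is that of \cite{BMR}, with the injectivity radius estimate
of \cite{CGT}. The triangulation is that of \cite[Thm.~3]{BDG}, whose bilipschitz
and combinatorial bounds are recorded in \cite{MW}. On each simplex it is the
Riemannian center of mass \cite{DVW}, the solution $x$ of
$\sum\lambda_i\exp_x^{-1}p_i=0$, so the implicit function theorem bounds its second
derivatives. By \cite{Wh1}, $K$ is a combinatorial manifold. We identify $M$ with
$K$.

From now on $T\geq2$ is an upper bound for the number of simplices of $K$. A
quantity is \emph{controlled} if it is at most $T^C$, and $\delta>0$ is a
\emph{controlled scale} if $1/\delta$ is controlled. In each statement, the
exponents in the conclusion depend only on $n$ and the exponents in the
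hypotheses, and they are uniform over any family of objects. We may therefore
apply such statements in succession, as long as the number of steps is bounded in
terms of $n$.

All our complexes have dimension at most $n$ and a controlled number of simplices.
A \emph{controlled point} is one whose barycentric coordinates are rational with
controlled denominators. A \emph{controlled simplex} is a linear simplex with
controlled vertices, lying in one simplex of the complex. \emph{Controlled
polyhedra} and \emph{subdivisions} are made of controlled simplices. A
\emph{controlled PL map} is one whose domain is a union of controlled simplices,
each mapped linearly into a simplex with its vertices going to controlled points.
The number of controlled points is itself controlled, so all these objects have a
controlled number of pieces.
\begin{lem}\label{lem:arith}
  \leavevmode
  \begin{enumerate}[label=(\alph*),leftmargin=*]
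  \item The members of any family of controlled polyhedra are subcomplexes of one
    controlled subdivision, whose mesh can be made less than a given controlled
    scale.
  \item Unions and intersections of controlled polyhedra are controlled, as are
    their images and preimages under controlled PL maps. A controlled PL map with
    finite fibers is simplicial for some controlled subdivisions.
  \item The distance between disjoint controlled polyhedra in $M$ is a controlled
    scale. A controlled PL embedding of a convex polyhedron in $M$ has controlled
    bilipschitz constant.
  \end{enumerate}
\end{lem}
\begin{proof}
  The dimension is bounded, so by Cramer's rule a controlled simplex is cut out by
  linear forms with controlled integer coefficients, and conversely the vertices of
  an arrangement of such hyperplanes are controlled. For (a), cut every simplex by
  all hyperplanes $\sum a_ix_i=0$ with integer coefficients $|a_i|\leq H$, for a
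  large controlled $H$. These decompositions agree on faces. Now take a derived
  subdivision, using as the center of each cell the barycenter of a maximal
  affinely independent set of its vertices.

  The first part of (b) also follows from Cramer's rule. For the second,
  triangulate the domain so that the map is linear on simplices, subdivide the
  target so that their images are subcomplexes, and pull this subdivision back.

  The altitudes of a controlled simplex are controlled scales. Hence a function
  which is bounded by $1$ and linear on the simplices of a controlled subdivision
  of $M$ has controlled Lipschitz constant. To get (c), apply this to a function
  equal to $0$ on one polyhedron and $1$ on the other, and then to the coordinates
  of the inverse of the embedding, extended by $0$ to the remaining vertices.
\end{proof}
Only finitely many isomorphism types of vertex stars occur in the complexes $K$.
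For each we fix a PL homeomorphism, defined over $\mathbb Q$, onto a cube in
$\R^n$, and call these maps \emph{charts}. A change of chart cuts a linear simplex
into a number of convex pieces bounded in terms of $n$.

\section{Cones in general position}

Let $X\subset M$ be a controlled polyhedron of dimension $p\leq n-3$, triangulated
as in Lemma \ref{lem:arith}(a). Let $P=v*X$ be the abstract cone on $X$, and let
$W=v*X^{(p-1)}$. A point is \emph{singular} for a map if some other point has the
same image. A set of negative dimension is understood to be empty.
\begin{thm}\label{thm:gp}
  Suppose the inclusion $X\to M$ has a nullhomotopy with controlled Lipschitz
  constant. Then it extends to a controlled PL map $F:P\to M$ with finite fibers.
  Moreover, $P$ contains a controlled polyhedron $S$ of dimension at most $p-2$ and
  pairs of controlled $(p-1)$-simplices $\alpha_i,\alpha_i'$ such that:
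  \begin{enumerate}[label=(\roman*),leftmargin=*]
  \item The boundaries of these simplices lie in $S$. Their interiors are disjoint
    from each other and from $S\cup W\cup X$.
  \item $F$ maps $\alpha_i$ and $\alpha_i'$ linearly onto the same $(p-1)$-simplex,
    whose interior has no other preimages.
  \item Every singular point of $F$ lies in $S$ or in some $\alpha_i\cup\alpha_i'$.
  \end{enumerate}
\end{thm}
\noindent We call interior points of $\alpha_i$ and $\alpha_i'$ with the same image
\emph{partners}.
\begin{proof}
  The nullhomotopy gives an extension $f:P\to M$ with controlled Lipschitz
  constant. Take a controlled subdivision $P'$ whose simplices have images of
  diameter less than a small $\epsi(n)$. Starting from $F=f$ on $X$, we extend $F$
  by repeating the following operation.

  Suppose $F$ has been defined on a polyhedron $\Gamma$ of dimension at most $j-1$,
  and $c*\Gamma$ is a cone in a simplex of $P'$ whose open part
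  $O=(c*\Gamma)\setminus\Gamma$ misses the current domain. Choose a chart $\psi$
  containing a ball of definite radius about $f(c)$, and subdivide $\Gamma$ so that
  $\psi F$ is linear on its simplices. Within the chart, decompose $F(X)$ and the
  image of each earlier open cone into relatively open convex \emph{pieces}. Let
  $\mathcal B$ consist of the empty set and the affine hulls of the pieces, of
  their pairwise intersections, and of the simplices of $\psi F(\Gamma)$. Choose a
  point $a$ within $\epsi$ of $\psi f(c)$ which lies in no proper subspace of the
  form $\aff(B\cup B')$ with $B,B'\in\mathcal B$. Set $\psi F(c)=a$ and extend
  linearly.

  The extension is injective on each simplex of the cone. In addition:
  \begin{enumerate}[leftmargin=*]
  \item If $R$ is a union of pieces or of pairwise intersections of pieces, then
    $\dim(F(O)\cap R)\leq j+\dim R-n$.
  \item The singular set of $F|_O$ lies in the union of a set of dimension at most
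    $2j-n$ and the cone on the singular set of $F|_\Gamma$ with $c$ removed. If
    $\psi F$ embeds $\Gamma$ in a proper affine subspace, then $F|_O$ is injective.
  \end{enumerate}
  Indeed, let $\gamma$ be a simplex of $\psi F(\Gamma)$ and let $B\in\mathcal B$.
  If $\aff(\gamma\cup B)$ is proper, then it misses $a$, so
  $(a*\gamma)\setminus\gamma$ misses $B$. Otherwise $\aff(a*\gamma)$ and $B$ span
  $\R^n$, and the dimension formula gives (1). Similarly, if
  $\aff(\gamma\cup\gamma')$ is proper, a common point of $a*\gamma$ and $a*\gamma'$
  other than $a$ has the same base point and the same cone coordinate in both.
  Otherwise these cones meet in dimension at most $2j-n$. This gives (2).

  We apply the operation in $p+3$ rounds. In round $j=0,\ldots,p$, we fill in the
  $j$-simplices of $P'$ not in $X$, one after another, each as the cone on its
  boundary. Since $p\leq n-3$, (1) and (2) show inductively that after round $j$
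  the singular set has dimension at most $j-3$.

  In the next round, for each $(p+1)$-simplex $\tau$ of $P'$ we subdivide
  $\partial\tau$ so that $\psi F$ is linear on simplices, and cone off only the
  $(p-1)$-skeleton of this subdivision from the barycenter of $\tau$. We also keep
  $a$ off the affine hulls of the $p$-simplices of $\psi F(\partial\tau)$. The
  singular set now has dimension at most $p-2$. What remains of $P$ is a disjoint
  union of open $(p+1)$-simplices, which we call \emph{holes}. The boundary of each
  hole is mapped by $\psi F$ to the boundary of a linear $(p+1)$-simplex.

  In the last round we fill in the holes, using the same charts. By (2), each hole
  is embedded. By (1), its image meets the image of the complement of the holes in
  dimension at most $2p+1-n\leq p-2$. The images of two holes meet in dimension at
  most $2p+2-n\leq p-1$, and those of three holes in dimension at most
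  $(p+1)+(p-1)-n\leq p-3$.

  It remains to see that $F$ can be taken to be controlled. The charts and the
  subdivisions of the sets $\Gamma$ can be fixed at the start of each round. Thus
  the number of subspaces to be avoided has a controlled bound $J$ which does not
  depend on the points $a$ chosen during that round. A cubical grid with more than
  $J$ points on a side is not covered by $J$ hyperplanes, so all these points can
  be taken from grids with the same controlled denominator. The denominators
  therefore grow only $p+3$ times. Likewise $F$ stays within $C(n)\epsi$ of $f$, so
  for small $\epsi$ each cone fits in its chart.

  Finally, make $F$ simplicial by Lemma \ref{lem:arith}(b). Let $S$ be the
  $(p-2)$-skeleton, and let $\alpha_i,\alpha_i'$ be the pairs of $(p-1)$-simplices
  with a common image. Their interiors lie in holes, which miss $W\cup X$.
\end{proof}

\section{Pushing a ball along thick columns}

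Write $B_r$ for the open ball of radius $r$ about $0\in\R^n$. A \emph{controlled
ball} is an embedding $\xi:B_4\to M$ with controlled bilipschitz constant, and a
set is \emph{engulfed} if it lies in $\xi(B_1)$ for some controlled ball. By a
radial reparametrization, it is enough that it lie in $\xi(B_2)$. Note that
$\xi(B_2)$ contains the $\delta$-neighborhood of $\xi(B_1)$ for a controlled scale
$\delta$.

Let $F:P=v*X\to M$ be a controlled PL map, with $\dim X\leq n-3$. For each simplex
$\sigma$ of $X$, put $\hat\sigma=v*\sigma$ and $H_\sigma=v*\partial\sigma$. Choose
a controlled interior point $b_\sigma\in\sigma$, and let
$q_\sigma:\hat\sigma\to\sigma$ be the projection parallel to $b_\sigma-v$. Its
fibers are segments running from $H_\sigma$ to $\sigma$, and it is injective on
$H_\sigma$.
\begin{thm}\label{thm:push}
  Let $A\subset M$ be an engulfed controlled polyhedron. For $\sigma$ in some set
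  of simplices of $X$, let $Y_\sigma,D_\sigma\subset\sigma$ be controlled polyhedra,
  and put
  $$O_\sigma=q_\sigma^{-1}(D_\sigma\setminus Y_\sigma)\setminus H_\sigma.$$
  Suppose that $F(H_\sigma\cup q_\sigma^{-1}Y_\sigma)\subset A$ for each $\sigma$,
  and that $F$ maps $\bigcup O_\sigma$ injectively into $M\setminus A$. Then
  $A\cup\bigcup F(q_\sigma^{-1}D_\sigma)$ is engulfed.
\end{thm}
\begin{proof}
  The columns we push along have corners, so we first need tubular neighborhoods
  for such objects. We build them from transverse fields, as in \cite{Wh2}.
  \begin{lem}\label{lem:tube}
    Let $E=\beta\times[a,b]$, where $\beta$ is a simplex, have controlled diameter
    and dimension $n-d$. Suppose $E$ is cut by walls $\beta\times\{s\}$ into slabs
    whose thicknesses are controlled scales. Let $\ph:E\to M$ be an embedding with
    controlled bilipschitz constant which is smooth on each slab, with controlled
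    second derivatives. Then for some controlled scale $\eta$, $\ph$ extends to an
    embedding
    $$\Phi:\beta\times[a,b+\eta]\times\{y\in\R^d:|y|\leq\eta\}\to M$$
    with controlled bilipschitz constant.
  \end{lem}
  \begin{proof}
    All Lipschitz constants in this proof are controlled. Using local orthonormal
    frames and a partition of unity, regard $TM$ isometrically as a Lipschitz
    subbundle of a trivial bundle $M\times\R^N$.

    Write $z=(x,s)\in E$. The derivative $\partial_x\ph$ is continuous across the
    walls, so its image $\mathcal E(z)$ is a Lipschitz field of subspaces. Let $w$
    be the component of $\partial_s\ph$ orthogonal to $\mathcal E$. Both $|w|$ and
    $1/|w|$ are controlled, so $u=w/|w|$ is Lipschitz on each slab. At a wall $u$
    has one-sided values $u_\pm$. The vectors $u_+$ and $-u_-$ are the images under
    the one-sided derivatives of $\ph$ of vectors whose $s$-components are
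    $1/|w_+|$ and $-1/|w_-|$. Since $\ph$ is bilipschitz, $|u_++u_-|\geq c$ for a
    controlled scale $c$.

    Let $e(x,s)$ be the average of $u(x,\cdot)$ over $[s-\rho,s+\rho]$, projected to
    $T_{\ph(z)}M\cap\mathcal E(z)^\perp$; here $u$ is extended past $a$ and $b$ to
    be constant in $s$. For $t\geq1/2$ we have
    $$\langle tu_++(1-t)u_-,u_+\rangle\geq\tfrac14|u_++u_-|^2,$$
    and symmetrically. So for a small enough controlled scale $\rho$, the field $e$
    is Lipschitz and $\langle e,u\rangle\geq c^2/8$ everywhere, for both values of
    $u$ at a wall.

    Let $\mathcal N(z)$ be the orthogonal complement of
    $\mathcal E(z)\oplus\R e(z)$ in $T_{\ph(z)}M$, and let $\Pi(z)$ be the
    projection onto it. Fix $z_*\in E$, identify $\mathcal N(z_*)$ with $\R^d$, and
    set
    $$\nu(z)=\Pi(z_J)\cdots\Pi(z_1):\R^d\to\mathcal N(z),\qquad
      z_i=z_*+\tfrac iJ(z-z_*).$$
    Consecutive projections differ by at most $\Lambda/J$ with $\Lambda$
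    controlled, so each factor multiplies lengths by at least $1-(\Lambda/J)^2$.
    For $J=\lceil2\Lambda^2\rceil$, the singular values of $\nu$ lie in $[1/2,1]$.
    Moreover, $\nu$ is Lipschitz, being a product of $J$ Lipschitz factors of norm
    at most $1$. Now define
    $$\Phi(x,s,y)=\exp_{\ph(z)}\bigl(\nu(z)y+\max(s-b,0)\,\partial_s\ph(z)\bigr),
      \qquad z=(x,\min(s,b)).$$
    This map is Lipschitz.

    For the lower bound, take $\eta\leq r$ and two points at distance at most $r$.
    Choose $z_0\in E$ within $3r$ of them, on the wall between them if there is
    one. In normal coordinates at $\ph(z_0)$, the derivative of $\Phi$ between the
    two points is almost everywhere within a controlled multiple of $r$ of one of
    the matrices $(\partial_x\ph,\partial_s^\pm\ph,\nu)(z_0)$. Every convex
    combination of these matrices has controlled inverse: its outer blocks are
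    controlled isomorphisms onto $\mathcal E$ and $\mathcal N$, and the inner
    product of its middle column with $e$ is a controlled scale. Integrating along
    a segment gives the lower bound when $r$ is a small enough controlled scale.
    For points farther apart than $r$, it follows from the lower bound for $\ph$
    once $\eta/r$ is a small enough controlled scale.
  \end{proof}
  Now give each $\hat\sigma$ a controlled triangulation on whose simplices $F$ is
  linear. Give $\sigma$ a controlled triangulation in which $Y_\sigma$, $D_\sigma$
  and the projections of all these simplices are subcomplexes. Over a simplex
  $\beta$ of the latter, the simplices of $\hat\sigma$ which project injectively
  onto a set containing $\beta$ are graphs of affine functions. Two such graphs
  coincide or are disjoint over the interior of $\beta$, since their intersection
  projects to a subcomplex. So the \emph{column} $q_\sigma^{-1}\beta$ is cut by
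  graphs $a_0<\cdots<a_m$ into slabs, each of which lies in one simplex by
  convexity. Parametrize the $i$th slab by $\beta\times[i-1,i]$, affinely on each
  fiber, and compose with $F$ to get $\ph:\beta\times[0,m]\to M$.

  We must engulf the columns for which the interior of $\beta$ lies in
  $D_\sigma\setminus(Y_\sigma\cup\partial\sigma)$. We do this in order of
  $\dim\beta$, treating all columns of one dimension simultaneously and adding
  their images to $A$. This takes at most $n$ rounds. In a given round,
  $\ph(\partial\beta\times[0,m]\cup\beta\times0)\subset A$ for each column, and the
  remaining parts of the columns are disjointly embedded in $M\setminus A$.

  Let $A\subset\xi(B_1)$ and $U=\xi(B_2)$. Let $\beta_\kappa\subset\beta$ be the set
  where all barycentric coordinates are at least $\kappa$. We can choose a
  controlled integer $1/\kappa$ such that
  \begin{equation}\label{eq:inU}
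    \ph(x,s)\in U\quad\text{whenever }x\notin\beta_{3\kappa}\text{ or }s\leq3\kappa.
  \end{equation}
  Over $\beta_\kappa$ the gaps $a_i-a_{i-1}$ are controlled scales. By Lemma
  \ref{lem:arith}(c) and Theorem \ref{thm:tri}, Lemma \ref{lem:tube} therefore
  applies to $\ph$ on $\beta_\kappa\times[\kappa,m]$. Call
  $\ph(\beta_{2\kappa}\times[2\kappa,m])$ the \emph{core} of the column. By Lemma
  \ref{lem:arith}(c) again, a controlled scale separates the core from $A$, from
  the other columns, and from the part of its own column outside
  $\beta_\kappa\times[\kappa,m]$. So after decreasing $\eta$, the \emph{tubes}
  $$\Phi\bigl(\beta_{2\kappa}\times[2\kappa,m+\eta]\times\{|y|\leq\eta\}\bigr)$$
  are disjoint, miss $A$, and meet the columns only in the cores.

  Let $\theta$ be the increasing homeomorphism of $[2\kappa,m+\eta]$ which sends
  $3\kappa$ to $m$ and is affine on either side. Let $\chi(x,y)\in[0,1]$ be a
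  function with controlled Lipschitz constant which is $1$ on
  $\beta_{3\kappa}\times0$ and $0$ on the boundary of
  $\beta_{2\kappa}\times\{|y|\leq\eta\}$. Define $h:M\to M$ to be
  $$(x,s,y)\mapsto\bigl(x,\ s+\chi(x,y)(\theta(s)-s),\ y\bigr)$$
  in each tube and the identity elsewhere. Since the tubes are disjoint and $M$ is
  a length space, $h$ is a homeomorphism with controlled bilipschitz constant.

  The set $A$ and the points of the columns outside the cores lie in $U$ and are
  fixed by $h$. For a point of a core, $h^{-1}\ph(x,s)=\ph(x,s')$ with $s'\leq s$,
  and $s'\leq3\kappa$ if $x\in\beta_{3\kappa}$. This lies in $U$ by \eqref{eq:inU}.
  Hence $h\xi(B_2)$ contains $A$ and all the columns, which completes the round.
\end{proof}

\section{Engulfing in boundedly many rounds}

We now combine the last two sections. In codimension three, which is needed for
$n=5$ and $6$, the singular set is too large for the induction to absorb the
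columns passing through it. We get around this by pushing through the sheets
$\alpha_i$ first, giving up the insides of those columns, and then pushing through
the sheets $\alpha_i'$.
\begin{thm}\label{thm:engulf}
  Let $p\leq n-3$, and suppose the inclusion $K^{(p)}\to M$ has a nullhomotopy with
  controlled Lipschitz constant. Then every controlled polyhedron $X\subset M$ of
  dimension at most $p$ is engulfed.
\end{thm}
\begin{proof}
  We induct on $p$, and may assume that $\dim X=p$. Make $X$ a subcomplex of a
  controlled subdivision of $K$. Sending each vertex to a vertex of its carrier in
  $K$ deforms $X$ linearly into $K^{(p)}$, so Theorem \ref{thm:gp} applies. Let
  $\Omega$ be the union of all the $\alpha_i$ and $\alpha_i'$, which we call
  \emph{sheets}.

  \emph{The set engulfed by induction.} Let $\sigma$ be a $p$-simplex of $X$. The
  sheets in $\hat\sigma$ have codimension two, and the other sheets meet
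  $\hat\sigma$ only in $S$. Choose $b_\sigma$ from a controlled grid so that
  $b_\sigma-v$ is parallel neither to a sheet in $\hat\sigma$ nor to a hyperplane
  spanned by two of them. Then $q_\sigma$ is injective on the affine hull of each
  sheet, and distinct hulls have distinct images. Thus there is a controlled
  polyhedron $Y_\sigma^0\subset\sigma$ of dimension at most $p-2$ such that each
  fiber over $\sigma\setminus Y_\sigma^0$ misses $S$ and contains at most one point
  of $\Omega$. Put
  $$\Omega^0=\Omega\cap\bigcup_{\dim\sigma=p}q_\sigma^{-1}Y_\sigma^0,\qquad
    Y_\sigma=Y_\sigma^0\cup q_\sigma\bigl(\hat\sigma\cap F^{-1}F(\Omega^0)\bigr),
    \qquad Z_\sigma=q_\sigma^{-1}Y_\sigma.$$
  For the other simplices $\sigma$ of $X$, in order of decreasing dimension, let
  $b_\sigma$ be the barycenter and put
  $$Y_\sigma=q_\sigma\Bigl(\hat\sigma\cap\Bigl(S\cup
    \bigcup_{\dim\tau>\dim\sigma}Z_\tau\Bigr)\Bigr),\qquad
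    Z_\sigma=q_\sigma^{-1}Y_\sigma.$$
  Here $\hat\sigma\cap Z_\tau\subset H_\tau$ projects injectively into $Y_\tau$. So
  every $Y_\sigma$ has dimension at most $p-2$. The controlled polyhedron
  $Z=\{v\}\cup\bigcup Z_\sigma$ contains $S$, and is either a point or of dimension
  at most $p-1$. Hence $F(Z)$ is engulfed. Moreover:
  \begin{enumerate}[leftmargin=*]
  \item[($*$)] If an interior point $z$ of a sheet lies in $Z$, so does its partner.
  \end{enumerate}
  To see this, it suffices to show that $z\in F^{-1}F(\Omega^0)$. Let
  $z\in\hat\sigma$. If $q_\sigma(z)\in Y_\sigma^0$, then $z\in\Omega^0$. If not, the
  fiber through $z$ contains a point of $F^{-1}F(\Omega^0)\subset S\cup\Omega$, and
  $z$ is the only point of $S\cup\Omega$ on this fiber.

  \emph{The lower-dimensional cones.} Let $0\leq j<p$, and suppose
  $A=F(Z\cup v*X^{(j-1)})$ is engulfed. For a $j$-simplex $\sigma$, the set
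  $\hat\sigma\setminus(H_\sigma\cup Z_\sigma)$ is disjoint from
  $Z\cup v*X^{(j-1)}$. It lies in $W\setminus S$, so it has no singular points.
  Theorem \ref{thm:push} with $D_\sigma=\sigma$ shows that $F(Z\cup v*X^{(j)})$ is
  engulfed. After $p$ such steps, $F(Z\cup W)$ is engulfed.

  \emph{The top-dimensional cones.} For a $p$-simplex $\sigma$, let $E_\sigma$ be
  the union of the projections of those $\alpha_i$ which lie in $\hat\sigma$, and
  define $E_\sigma'$ similarly from the $\alpha_i'$. Then
  $E_\sigma\cap E_\sigma'\subset Y_\sigma$. Make these three sets subcomplexes of a
  controlled triangulation of $\sigma$, and subdivide barycentrically. Let
  $D_\sigma$ be the union of the closed simplices with a vertex in
  $E_\sigma\setminus Y_\sigma$, and $D_\sigma'$ the union of the others. The three
  subcomplexes are now full, and no edge joins a vertex of
  $E_\sigma\setminus Y_\sigma$ to a vertex of $E_\sigma'\setminus Y_\sigma$.
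  Therefore
  $$D_\sigma\cup D_\sigma'=\sigma,\qquad D_\sigma\cap E_\sigma'\subset Y_\sigma,
    \qquad D_\sigma'\cap E_\sigma\subset Y_\sigma.$$

  Apply Theorem \ref{thm:push} to $A=F(Z\cup W)$ and the pairs
  $(Y_\sigma,D_\sigma)$. The sets $O_\sigma$ miss $Z\cup W$. A singular point in one
  of them is interior to some $\alpha_i$. Its partner is interior to $\alpha_i'$, so
  it lies neither in $W$ nor in any $O_\tau$, and by ($*$) it does not lie in $Z$.
  So the hypotheses hold, and $F(Z\cup W\cup\bigcup q_\sigma^{-1}D_\sigma)$ is
  engulfed. Of this we retain only $F(R)$, where
  $$R=Z\cup W\cup\bigcup_\sigma\bigl(D_\sigma\cup
    q_\sigma^{-1}(D_\sigma\cap D_\sigma')\bigr).$$

  Now apply Theorem \ref{thm:push} to $A=F(R)$ and the pairs
  $(Y_\sigma\cup(D_\sigma\cap D_\sigma'),\,D_\sigma')$. The new sets $O_\sigma$ miss
  $R$. A singular point in one of them is interior to some $\alpha_i'$. Its partner
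  is interior to $\alpha_i\subset\hat\tau$, say, and lies outside $Z\cup W\cup X$.
  It projects into $E_\tau\setminus Y_\tau$, which misses $D_\tau'$. So the partner
  lies in neither $R$ nor $O_\tau$, and the hypotheses hold again. The resulting
  engulfed set contains $F(X)=X$.
\end{proof}

\section{From two balls to a sphere}

The passage from a cover by two balls to a homeomorphism goes back to Mazur
\cite{Maz} and Brown \cite{Bro}; for Lipschitz versions of their theorem see
\cite[\S7]{LV}. The construction is infinite, but it can be made self-similar, and
then only finitely many of its stages affect the bilipschitz constant.
\begin{thm}\label{thm:sphere}
  Let $n\geq5$ and $p=\lfloor n/2\rfloor$. If the inclusion $K^{(p)}\to M$ has a
  nullhomotopy with controlled Lipschitz constant, then $\bil(M)$ is controlled.
\end{thm}
\begin{proof}
  Let $X_1=K^{(p)}$, and let $X_2$ be the subcomplex of the barycentric subdivision
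  spanned by the vertices outside $X_1$. Both have dimension at most $p\leq n-3$,
  so both are engulfed by Theorem \ref{thm:engulf}. Every point of $M$ has the form
  $(1-t)x_1+tx_2$ with $x_i\in X_i$. Thus there are controlled balls $\xi_1,\xi_2$
  and a controlled scale $\delta$ with $\{t\leq\delta\}\subset\xi_1(B_1)$ and
  $\{t\geq1-\delta\}\subset\xi_2(B_1)$.

  Let $\theta$ be the increasing homeomorphism of $[0,1]$ which sends $\delta$ to
  $1-\delta$ and is affine on either side. Replacing $t$ by $\theta(t)$ multiplies
  each barycentric coordinate by $\theta(t)/t$ or $(1-\theta(t))/(1-t)$. These
  functions have controlled Lipschitz constants, and the same holds for
  $\theta^{-1}$. Composing $\xi_1$ with this homeomorphism, we obtain
  $M=\xi_1(B_1)\cup\xi_2(B_1)$.

  A point $\xi_2(y)$ with $|y|=7/2$ lies in $\xi_1(B_1)$. Reparametrize $\xi_1$
  inside $B_2$ so that this point becomes $\xi_1(0)$, and do the same with the
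  indices reversed. Then $M=\xi_1(B_2)\cup\xi_2(B_2)$, and for some controlled scale
  $r<1$,
  $$\xi_1(B_r)\cap\xi_2(B_3)=\xi_2(B_r)\cap\xi_1(B_3)=\emptyset.$$
  Let $\lambda=2/r$. Let $\rho$ be the radial homeomorphism of $B_4$ which is
  multiplication by $\lambda$ on $B_r$, the identity outside $B_3$, and affine in
  the radius in between. Extending each factor by the identity, put
  $$G=(\xi_2\rho^{-1}\xi_2^{-1})\circ(\xi_1\rho\,\xi_1^{-1}):M\to M.$$
  This homeomorphism has controlled bilipschitz constant and satisfies:
  \begin{enumerate}[leftmargin=*]
  \item $G\xi_1(x)=\xi_1(\lambda x)$ for $|x|<r/\lambda$;
  \item $G\xi_2(y)=\xi_2(y/\lambda)$ for $|y|<r$;
  \item $G(M\setminus\xi_1(B_r))\subset\xi_2(B_r)$.
  \end{enumerate}
  Define $\Psi:\R^n\to M$ by $\Psi(x)=G^k\xi_1(\lambda^{-k}x)$ for any $k\geq0$ with
  $|x|<r\lambda^k$. By (1) this does not depend on $k$. So $\Psi$ is an open
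  embedding with $\Psi(\lambda x)=G\Psi(x)$, and by (2) and (3) its image is
  $M\setminus\{\xi_2(0)\}$.

  On $B_{r\lambda^3}$, the bilipschitz constant of $\Psi$ is controlled. If
  $r\lambda\leq|x|\leq r\lambda^2$, then $\Psi(x)\in\xi_2(B_r)$ by (3), and so
  $$\xi_2^{-1}\Psi(\lambda^jx)=\lambda^{-j}\xi_2^{-1}\Psi(x)\qquad(j\geq0).$$
  Hence near $\lambda^jx$, the map $\Psi$ scales distances by $\lambda^{-2j}$, up to
  a controlled factor independent of $j$. The inverse of stereographic projection
  does the same. Thus $\Psi$ defines a homeomorphism
  $S^n=\R^n\cup\{\infty\}\to M$ with controlled local bilipschitz constant away from
  one point. Since both are length spaces, the bound holds globally.
\end{proof}

\section{Isoperimetry and nullhomotopies}

To finish we need the Hurewicz theorem with polynomial bounds. For related
effective versions see \cite{NR,FFWZ}; the cancellation argument below is
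Brouwer's, and is made quantitative in another setting in \cite{CDMW}.
\begin{thm}\label{thm:hur}
  Suppose every edge loop of length $\ell$ in $K$ has a van Kampen diagram with at
  most $T\ell$ triangles, and for $2\leq k\leq p$ every integral simplicial
  $k$-cycle $z$ bounds a chain of $\ell^1$ norm at most $T\|z\|_1$. Then the
  inclusion $K^{(p)}\to K$ has a nullhomotopy with controlled Lipschitz constant.
\end{thm}
\begin{proof}
  In this proof a map or homotopy is called controlled if its Lipschitz constant
  is. A concatenation of a controlled number of controlled homotopies is
  controlled.

  The vertices can be contracted along edge paths. Suppose $K^{(k-1)}$ has been
  contracted to a vertex, where $k\leq p$. To extend over the $k$-simplices, it
  suffices to find a controlled nullhomotopy of any controlled map
  $f:[0,1]^k/\partial\to K$ which sends the base point to a vertex. By simplicial
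  approximation, we may assume $f$ is simplicial on a regular triangulation of the
  cube whose mesh is a controlled scale. If $k=1$, we push the loop across the
  cells of a van Kampen diagram one at a time.

  Let $k\geq2$, and let $\pi:K\to Q=K/K^{(k-1)}$ be the quotient map. Extending the
  contraction of $K^{(k-1)}$ over at most $n$ further skeleta gives a controlled
  homotopy from the identity to $g\pi$ for a controlled $g:Q\to K$. So it is enough
  to contract $\pi f$ in $Q$.

  The map $\pi f$ is \emph{standard}: it is constant outside a controlled number of
  simplices with disjoint interiors, each of which is sent onto a $k$-simplex of
  $K$ by an affine map with controlled bilipschitz constant. The cycle carried by
  $f$ equals $\sum\pm\partial\tau_i$ for a controlled number of $(k+1)$-simplices
  $\tau_i$. Concatenating fixed simplicial models of their attaching maps gives
  another standard map to $Q$. This has the same degree as $\pi f$ over each
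  $k$-simplex, and has a controlled nullhomotopy through the $\tau_i$.

  Finally, standard maps with the same degrees are joined by a controlled homotopy.
  Shrink their simplices to a common controlled scale, much smaller than the
  distances between them. Deform the affine maps so that those with the same target
  and sign are translates, and those with opposite signs are mirror images. Since
  $k\geq2$, the small simplices can be moved around one another, one at a time,
  along paths of controlled length. Cancel each pair of opposite signs by placing
  it symmetrically about a hyperplane and sliding both members into that
  hyperplane. Then move the remaining simplices to matching positions.
\end{proof}

We pass from $M$ to $K$ by the deformation theorem, in the following form. If an
integral simplicial cycle in $K$ bounds a Lipschitz chain of mass $\mu$, then it
bounds a simplicial chain of norm at most $C(n)\mu$; see \cite{FF} and
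\cite[\S3]{CDMW}. If an edge loop bounds a Lipschitz disk of area $\mu$, then it
has a van Kampen diagram with at most $C(n)\mu$ triangles; see \cite{Bri}. Both are
proved one simplex at a time, which is why the constants depend only on $n$.

\begin{proof}[Proof of Theorems \ref{thm:lip} and \ref{thm:iso}]
  If $\iso(M)$ is finite, the hypotheses of Theorem \ref{thm:hur} hold with
  $p=\lfloor n/2\rfloor$ and $T=C(n)\iso(M)$. Theorem \ref{thm:sphere} then gives
  the upper bound in Theorem \ref{thm:iso}.

  Now let $f$ and $g$ be as in Theorem \ref{thm:lip}. Since $gf$ has degree one
  modulo $2$, the map $g$ is onto, so $\vol M\leq C(n)L^n$. Loops and cycles of
  dimension $1\leq k<n$ in $S^n$ satisfy a linear isoperimetric inequality. Thus we
  can fill a loop or $k$-cycle $z$ in $M$ by the track of the homotopy together
  with the image under $g$ of a filling of $f(z)$, with isoperimetric constant
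  $C(n)L^{2k+1}$. Hence $\iso(M)\leq C(n)L^{n+1}$, which proves Theorem
  \ref{thm:lip}. The case $g=f^{-1}$ is the lower bound in Theorem \ref{thm:iso}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
  Each column of a boundary matrix of $K$ has at most $n+1$ nonzero entries, all
  $\pm1$. By Hadamard's inequality, all minors are at most $e^{C(n)V}$. Let
  $z\neq0$ be a simplicial $k$-cycle with $2\leq k\leq n/2$. Take any integral
  filling of $z$, and a nonzero minor $\Delta$ of maximal size. By subtracting
  integral cycles, we can reduce modulo $\Delta$ the coefficients of the filling
  outside the columns of this minor. Cramer's rule then bounds the other
  coefficients by $e^{C(n)V}\|z\|_1$. Theorems \ref{thm:hur} and \ref{thm:sphere}
  with $T=De^{C(n)V}$ give the upper bound.

  For the examples, write $S^n=U\cup_NU'$, where $U$ is the boundary connected sum
  of two copies of $S^2\times D^{n-2}$, and $U'$ is that of two copies of
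  $D^3\times S^{n-3}$. Sliding the two $2$-handles over each other gives a
  diffeomorphism $\phi$ of $U$ which acts on $H_2(U)=\mathbb Z^2$ by
  $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Fix metrics on
  $U$, $U'$ and the mapping cylinder of $\phi|_N$ which agree with one product
  metric near each copy of $N$. Insert $k$ copies of the cylinder between $U$ and
  $U'$. After a fixed rescaling, the result $M_k$ has bounded geometry and volume
  comparable to $k$. It is diffeomorphic to $S^n$, because $\phi|_N$ extends over
  $U$.

  The pieces are simply connected, of three fixed types, and meet along connected
  boundaries. So a loop of length $\ell\geq1$ can be pushed, one unit segment at a
  time, into an arc running along the chain, at a cost in area of $O(\ell)$. Thus
  $D$ is bounded. On the other hand, fix a cycle in $U$ representing a nonzero class
  $a$. Under the isomorphism $H_3(U',N)\cong H_2(U)$ given by $S^n=U\cup_NU'$, any
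  filling of this cycle in $M_k$ restricts to a relative cycle in $U'$ representing
  $A^{\pm k}a$. Its mass is therefore at least exponential in $k$, and so is
  $\bil(M_k)$ by Theorem \ref{thm:iso}.
\end{proof}

\end{document}
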